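\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\betac}{\beta_{\mathrm c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Weak Mixing and Analyticity around the Transition Line]{Weak Mixing and Analyticity of the Pressure around the Transition Line of the Ising and Potts Models}
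\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ising model on \(\Zd\), \(d\geq 2\), at any \(\beta>\betac\), with a small field and an arbitrary small finite range perturbation of the interaction. We prove that weak mixing and analyticity of the pressure both hold outside of an analytic hypersurface and both fail on it. Along the hypersurface there are exactly two ergodic Gibbs measures, and they and the pressure vary analytically. This extends Ott's theorem on weak mixing and analyticity to a full neighbourhood of the first order transition line in the space of interactions. For the ordered \(q\)-state Potts model we obtain the complete Gibbs phase rule, with analytic strata, when \(d=2\), and in higher dimensions under two standard hypotheses on the random cluster model. The proof of analyticity uses the Glauber dynamic to produce a contour model with signed weights. The proof of weak mixing uses an exploration that preserves the convergence of its cluster expansion.
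\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Perturbed Models and Their Pressure}

Fix integers \(d,q\geq 2\) and reals \(\beta,\kappa>0\). Spins take values in \(\Z_q=\Z/q\Z\). An \emph{interaction} is a family \(\Phi=(\Phi_A)\), indexed by the finite connected subsets of \(\Zd\), where \(\Phi_A\) is a function of the spins in \(A\). Let \(\cB\) be the Banach space of real translation invariant interactions with
\[
\|\Phi\|=\sup_{v\in\Zd}\sum_{A\ni v}e^{\kappa|A|}\|\Phi_A\|_\infty<\infty .
\]
Every translation invariant finite range potential can be written in this form. The Gibbs measure in a finite set \(V\) with boundary condition \(\eta\) is
\[
\mu^\eta_{V,\Phi}(\sigma)=\frac{1}{Z^\eta_{V,\Phi}}\exp\Big(2\beta\sum_{\substack{u\sim v\\ \{u,v\}\cap V\neq\varnothing}}\one_{\sigma_u=\sigma_v}+\sum_{A\cap V\neq\varnothing}\Phi_A(\sigma)\Big),
\]
where \(\sigma=\eta\) outside of \(V\). With \(B_N=[-N,N]^d\cap\Zd\), the \emph{pressure} is
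\[
\psi(\Phi)=\lim_{N\to\infty}|B_N|^{-1}\log Z^\eta_{B_N,\Phi}.
\]
For \(\Phi=0\) this is the Potts model, whose critical point is denoted by \(\betac\). If also \(q=2\), it is the Ising model at inverse temperature \(\beta\) and zero field. A magnetic field \(h\) and a change of \(\beta\) are particular choices of \(\Phi\).

\subsection{The Problem of Analyticity Near the Transition Line}

Ott~\cite{Ott1} proved that the Ising model is weak mixing and has an analytic pressure at every \((\beta,h)\notin[\betac,\infty)\times\{0\}\). At these points he also obtains analyticity under small finite range perturbations. For \(\beta>\betac\), the admissible size of the perturbation is necessarily \(O(|h|)\), since a perturbation may cancel the field. The region around the transition line is thus left open, and it is there that one expects the singularities of the perturbed model. At very low temperature, this region is understood.
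\begin{itemize}
\item Pirogov--Sinai theory \cite{PS,Z84} gives the phase diagram and all periodic Gibbs measures. The strata of the diagram are analytic \cite{Z87}; see also \cite{BI,BBCK}. For uniqueness among all Gibbs measures, see \cite{Mar}.
\item The pressure cannot be continued analytically through the coexistence points \cite{Isakov,FP}.
\end{itemize}
The following results are not perturbative in the temperature.
\begin{itemize}
\item Along the line \(h=0\), \(\beta>\betac\), the pressure \cite{Ott2} and the spontaneous magnetization \cite{DG} are analytic in \(\beta\). The paper \cite{Ott2} also allows local perturbations of the random cluster measure. These do not include a perturbation that breaks the spin flip symmetry, which acts on whole clusters.
\item In the weak mixing regime, uniqueness is stable under small perturbations of the Glauber dynamic \cite{CD}.
\item For \(\beta>\betac\), non-uniqueness persists in a small staggered field \cite{JL}.
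\end{itemize}
We determine where weak mixing and analyticity hold in a full neighbourhood of each point of \((\betac,\infty)\times\{0\}\). The perturbed models need not have any spin symmetry, nor satisfy the FKG inequality or the Lee--Yang theorem.

\subsection{Notations, Conventions and Hypotheses}

Distances and diameters are taken in the supremum norm. We set \(\alpha=(d-1)/d\), and write \(\|\mu-\nu\|_S\) for the total variation distance between the laws of the spins in \(S\). The constants \(c,C>0\) may change from line to line.

A scale \(L\) will be fixed later. The \emph{block} \(x\in\Zd\) consists of the sites \(b(x)=Lx+\{0,\dots,L-1\}^d\). For a set \(X\) of blocks, \(b(X)\) is the set of their sites and \(E(X)\) is the set of edges whose lexicographically first endpoint is in \(b(X)\). We write \(X^{+r}\) for the \(r\)-neighbourhood of \(X\), and \(X^+=X^{+1}\). Blocks at distance \(1\) are adjacent, and \(\partial X\) is the set of blocks of \(X\) adjacent to \(X^c\). The \emph{holes} of a finite connected \(X\) are the finite components of \(X^c\), and its \emph{fill} \(\bar X\) is the union of \(X\) and its holes. By the isoperimetric inequality and by counting neighbours,
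\begin{equation}\label{eq:iso}
|\bar X|^{\alpha}\leq |X|,\qquad \sum_{O\text{ hole of }X}|\partial O|\leq 3^d|X|.
\end{equation}
If two finite connected sets are disjoint, then their fills are disjoint or the fill of one lies in a hole of the other.

We call \(\Phi\) \emph{weak mixing} if for each \(a\in(0,1)\) there are \(C,c>0\) such that
\[
\|\mu^\eta_{B_N,\Phi}-\mu^{\eta'}_{B_N,\Phi}\|_{B_{aN}}\leq Ce^{-cN}\qquad\text{for all }N,\eta,\eta'.
\]
We call it \emph{ratio weak mixing} if the same bound holds for \(|\mu^\eta_{B_N,\Phi}(\zeta)/\mu^{\eta'}_{B_N,\Phi}(\zeta)-1|\), uniformly over the configurations \(\zeta\) in \(B_{aN}\).

Let \(\phi^1_V,\phi^0_V\) be the wired and free random cluster measures with parameters \(p=1-e^{-2\beta}\) and \(q\), and let \(\phi\) be the wired measure on \(\Zd\); see \cite{Grimmett}. We use two properties of the \emph{unperturbed} model.
\begin{enumerate}[label=(H\arabic*)]
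\item\label{H1} \(\phi^1_{B_n}(e\text{ open})-\phi^0_{B_n}(e\text{ open})\leq Ce^{-cn}\) for the edges \(e\) containing \(0\).
\item\label{H2} With \(\phi\)-probability at least \(1-Ce^{-cn}\), the restriction of the configuration to a cube of side \(n\) has exactly one cluster of diameter at least \(n/10\), and this cluster touches all faces of the cube.
\end{enumerate}
Both hold for every \(\beta>\betac\) if \(q=2\) or \(d=2\). For \(q=2\) and \(d\geq3\), \ref{H1} follows from \cite[Corollary 1.4]{DGR}, and \ref{H2} from \cite{Pisztora,Bodineau}. For \(d=2\), both follow by duality from subcritical sharpness \cite{BD,DRT}. See also the discussion in \cite{DG}.

\subsection{Results}

In both theorems we assume that \(\beta>\betac\) and that \ref{H1} and \ref{H2} hold. In particular, they apply to all \(\beta>\betac\) for the Ising model in any dimension \(d\geq2\), and for the planar Potts model with any \(q\).

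\begin{theorem}\label{thm:analytic}
There are an open neighbourhood \(\cU\) of \(0\) in \(\cB\) and \(C^1\) functions \(\psi_i:\cU\to\R\), \(i\in\Z_q\), with linearly independent differentials, such that \(\psi=\max_i\psi_i\) on \(\cU\). For every non-empty \(I\subset\Z_q\), the set
\[
\cM_I=\{\Phi\in\cU:\ \psi_i(\Phi)=\psi(\Phi)\text{ if and only if }i\in I\}
\]
has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is a non-empty real analytic submanifold of codimension \(|I|-1\).
\item Each \(\Phi\in\cM_I\) has exactly \(|I|\) ergodic Gibbs measures \(\mu^i_\Phi\), \(i\in I\).
\item The pressure and the maps \(\Phi\mapsto\mu^i_\Phi(G)\), for \(i\in I\) and \(G\) a local function, are analytic on \(\cM_I\). Around each point they extend to a complex neighbourhood that does not depend on \(G\).
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:mixing}
For \(\Phi\in\cU\) of finite range, the following are equivalent:
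\begin{enumerate}[label=(\roman*)]
\item \(\Phi\in\cM_{\{i\}}\) for some \(i\);
\item \(\psi\) is analytic in a neighbourhood of \(\Phi\) in \(\cB\);
\item \(\Phi\) has a unique Gibbs measure;
\item \(\Phi\) is weak mixing;
\item \(\Phi\) is ratio weak mixing.
\end{enumerate}
\end{theorem}
\begin{proof}
The set \(\cM_{\{i\}}\) is open, and \(\psi\) is not differentiable at the points of \(\cM_I\) if \(|I|\geq2\). So Theorem~\ref{thm:analytic} gives (i)\(\Leftrightarrow\)(ii), as well as (iii)\(\Rightarrow\)(i). Clearly (v)\(\Rightarrow\)(iv)\(\Rightarrow\)(iii). The implication (i)\(\Rightarrow\)(v) is Theorem~\ref{thm:relax}.
\end{proof}

\begin{corollary}\label{cor:Ising}
Let \(d\geq2\), and let \(\psi(\beta,h,t)\) be the pressure of the Ising model perturbed by \(t_1W_1+\dots+t_mW_m\), where the \(W_k\) are translation invariant finite range potentials. In a neighbourhood of \(\{(\beta,h,0):\beta\geq0,\ (\beta,h)\neq(\betac,0)\}\), the points where \(\psi\) is not analytic form exactly an analytic hypersurface \(h=h_{\mathrm c}(\beta,t)\) through the line \(\{(\beta,0,0):\beta>\betac\}\). The function \(\psi(\beta,h_{\mathrm c}(\beta,t),t)\) is analytic.
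\end{corollary}
\begin{proof}
Near the points that are not on the line, use \cite[Corollary 1.4 and Remark 2]{Ott1}. Near a point of the line, use Theorem~\ref{thm:analytic}: by \eqref{eq:matrix} below, the direction of the field is transversal to \(\cM_{\Z_2}\).
\end{proof}

\begin{remark}
If the \(W_k\) are even, then \(h_{\mathrm c}=0\) by symmetry. For \(t=0\), Theorem~\ref{thm:analytic} thus contains the two results of \cite{Ott2,DG} on the Ising model quoted above. In view of \cite{Isakov}, the \(\psi_i\) cannot in general be chosen analytic on \(\cU\).
\end{remark}

\begin{remark}
Weak mixing is stated here for boxes, as in \cite{Ott2,DGR,DG}, whereas \cite{Ott1} allows arbitrary pairs of sets. For monotone models the first form implies the second. We do not prove the second form for non-monotone perturbations. For \(q\geq3\) and \(d\geq3\), our results are conditional on \ref{H1} and \ref{H2}.
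\end{remark}

\subsection{Organization of the Paper}

Section~\ref{sec:info} writes a pure phase of the unperturbed model as a local function of independent variables plus a sum of rare flips, each determined near its own boundary. Section~\ref{sec:contours} deduces a contour model for the perturbed system and bounds its partition functions. Theorem~\ref{thm:analytic} is proved in Section~\ref{sec:conclusion}, and the mixing estimate in Section~\ref{sec:relax}. The appendix collects what we need about cluster expansions.

\section{Information Percolation in the Ordered Phase}\label{sec:info}

The space-time coarse graining used here comes from \cite{Ott1,Ott2}, which builds on \cite{MO,HS}. That the gradient of the ordered Potts model is a finitary function of independent variables was shown in \cite{RS}. We need a description of the spins themselves.

\subsection*{Glauber Dynamic}
Attach independent uniform variables \(u_{e,t}\in[0,1]\) to the edges \(e\) and the integers \(t\geq0\). Time is counted backwards: sweep \(t\) follows sweep \(t+1\). During sweep \(t\) the edges are updated in lexicographic order. If the endpoints of \(e\) are connected without using \(e\), its new state is \(\one\{u_{e,t}\leq p\}\). Otherwise it is \(\one\{u_{e,t}\leq p/(p+q(1-p))\}\). This rule is monotone and preserves the random cluster measure in a cube, with wired or free boundary condition. The \emph{upper chain} in a cube is wired and starts with all edges open. The \emph{lower chain} is free and starts with all edges closed.

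The stationary wired chains in \(B_n\), obtained by coupling from the past, decrease as \(n\to\infty\) to a process \(\omega\) with law \(\phi\) at each instant. It lies between the lower and upper chains of any cube. It follows the same update rule, infinite clusters being regarded as connected to each other. Indeed, a finite cluster of the limit is a cluster of the chain in \(B_n\) for large \(n\).

Let \(u(n)\) be the largest probability, over edges \(e\ni0\), that the upper and lower chains in \(B_n\) differ at \(e\) after \(n\) sweeps. It is non-increasing in \(n\). The next argument is due to Martinelli and Olivieri \cite{MO}; see also \cite{HS}.

\begin{lemma}\label{lem:MO}
\(u(n)=O(n^{-k})\) for every \(k\).
\end{lemma}
\begin{proof}
Comparison with the chains in a fixed large box and \ref{H1} give \(u(n)\to0\). Let \(1\leq s\leq n\), and run both chains in \(B_{2n}\) for \(2n\) sweeps. The probability that they differ somewhere in \(B_s\) after \(n\) sweeps, and at \(e\) at the end, is at most \(Cs^du(n)^2\).

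If they agree in \(B_s\) after \(n\) sweeps, they coincide there with the stationary wired chain in \(B_{2n}\). Afterwards they stay between the free and the wired chain in \(B_s\) started from the configuration of that stationary chain. The law of this configuration is stochastically between \(\phi^0_{B_s}\) and \(\phi^1_{B_s}\). By \ref{H1}, the last two chains differ at \(e\) with probability at most \(Ce^{-cs}\). Hence
\[
u(2n)\leq Cs^du(n)^2+Ce^{-cs}.
\]
Take \(s=\min(n,\lceil C'\log(1/u(n))\rceil)\) with \(C'\) large. For large \(n\) this gives \(u(2n)\leq u(n)^{3/2}+Ce^{-cn}\), and the claim follows.
\end{proof}

\subsection*{Flips}
Fix an edge configuration. A cluster or an open path is \emph{large} if its diameter is at least \(L/2\), and \emph{small} otherwise. A small cluster is \emph{rooted} in the block containing its first site. A block \(x\) is \emph{regular} if each \(b(y)\), \(y\in x^+\), contains a large open path, and all large open paths in \(b(x^+)\) are connected inside \(b(x^+)\). A \emph{flip} is a finitely supported function \(\Zd\to\Z_q\) that is constant on clusters. Its \emph{boundary} is the set of edges across which it changes.

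\begin{lemma}\label{lem:generate}
Let \((X_k)\) be sets of blocks, at mutual distances at least \(2\), whose union contains all irregular blocks. The group of flips is generated by the indicators of small clusters and by the flips whose boundary lies in a single \(E(X_k)\).
\end{lemma}
\begin{proof}
In each block containing a large open path, select one. Give every site a label. A site of a large cluster is labelled by its cluster. A site of a small cluster rooted in \(y\) is labelled by the cluster of the path selected in \(y\), or by \(\varnothing\) if there is none. If \(x\) is regular, both endpoints of any edge of \(E(x)\) are labelled by the cluster containing the large paths of \(b(x^+)\).

Consider a large finite cluster, and let \(J\) be the set of sites labelled by it. Then \(J\) is the union of this cluster and of finitely many small ones, so it suffices to generate \(\one_J\). The gradient of \(\one_J\) is supported in \(\bigcup_kE(X_k)\). A plaquette meets at most one of the sets \(E(X_k)\). The restriction of the gradient to \(E(X_k)\) therefore sums to zero around every plaquette, and is the gradient of a function \(\xi_k\). As \(d\geq2\), we can take \(\xi_k\) finitely supported. Each \(\xi_k\) is a flip and \(\one_J=\sum_k\xi_k\).
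\end{proof}

\subsection*{Coarse Graining}
A \emph{cell} is a pair \(z=(x,j)\in\Zd\times\Z_{\geq0}\); we call \(j\) its \emph{depth}. It stands for the edges \(E(x)\) during the sweeps \(jL\leq t<(j+1)L\). Let \(U_z\) collect the corresponding \(u_{e,t}\) and one additional independent uniform variable. The law of \(U=(U_z)\) is denoted by \(\p\). Neighbourhoods and adjacency of cells are defined as for blocks. The variables \emph{above} a set \(X\) of blocks are the \(U_{(x,j)}\) with \(x\in X\).

Run the upper and lower chains in \(b(x^{+2})\), beginning with sweep \((j+2)L-1\). The cell \((x,j)\) is \emph{good} if
\begin{itemize}
\item the two chains agree on \(E(x^+)\) after each sweep \(t\in[jL,(j+1)L]\);
\item at each instant of the sweeps of the cell, \(x\) is regular in the common configuration, and remains so if any one edge is closed.
\end{itemize}
Otherwise it is \emph{bad}. The state of \(z\) depends only on the variables in \(z^{+2}\). Only polynomially many (in \(L\)) edges and configurations are involved, and the common configuration is that of \(\omega\). By Lemma~\ref{lem:MO}, \ref{H2} and finite energy, \(\pi_L=\p(z\text{ bad})\) tends to \(0\) as \(L\to\infty\).

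Call \(z\) \emph{dangerous} if \(\p(z\text{ bad}\mid U_T)>\sqrt{\pi_L}\) for some \(T\subset z^{+2}\). Bad cells are dangerous. By Markov's inequality, a cell is dangerous with probability at most \(2^{5^{d+1}}\sqrt{\pi_L}\). Any finite set \(S\) of cells contains at least \(9^{-d-1}|S|\) cells with disjoint \(2\)-neighbourhoods. So for any given \(\theta>0\), and \(L\) large enough,
\begin{equation}\label{eq:danger}
\p(\text{all cells of }S\text{ are dangerous})\leq\big(2^{5^{d+1}}\sqrt{\pi_L}\big)^{9^{-d-1}|S|}\leq\theta^{4|S|}.
\end{equation}
We take \(\theta\) small, so that the connected components of bad cells are almost surely finite.

\begin{lemma}\label{lem:local}
If \(\Gamma\) is a component of bad cells, the process \(\omega\) in the cells of \(\Gamma^+\) can be computed from \(\Gamma\) and the variables in \(\Gamma^{+3}\).
\end{lemma}
\begin{proof}
The cells of \(\Gamma^+\setminus\Gamma\) are good, so the process is known there. We compute the updates in \(\Gamma\) in chronological order. Consider an update of \(e\) in \((x,j)\in\Gamma\), and let \(\Gamma_j=\{y:(y,j)\in\Gamma\}\). The current state of \(E(\Gamma_j^+)\) is known, since the last update of each of these edges took place in \(\Gamma^+\).

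Close \(e\). Its endpoints are disconnected if and only if some flip distinguishes them. Apply Lemma~\ref{lem:generate} to the sections at depth \(j\) of the bad components. It shows that such a flip exists if and only if the endpoints are distinguished by a small cluster or by a flip with boundary in \(E(\Gamma_j)\). Both can be read from \(E(\Gamma_j^+)\).
\end{proof}

\subsection*{Encoding of the Spins}
An \emph{animal} is a finite set \(\Gamma\) of cells that is connected by steps of length at most \(5\) and contains a cell of depth at most \(5\). Its \emph{support} \(\supp\Gamma\) is the projection of \(\Gamma^{+3}\) on \(\Zd\). At most \(C^n\) animals with \(n\) cells have a given block in the fill of their support, where \(C=C(d)\). An animal is \emph{active} if it is a component of bad cells that contains a cell of depth \(0\). Let \(\one_\Gamma\) be the indicator of this event.

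Consider \(\omega\) after sweep \(0\). For each good cell \((x,0)\), use its additional variable to give independent uniform spins to the small clusters rooted in \(x\). Give spin \(0\) to all other sites, and call the result \(\sigma^\circ\). For each active \(\Gamma\), consider the finite group generated by the indicators of the small clusters rooted in \(\Gamma_0\) and the flips with boundary in \(E(\Gamma_0)\). Use the additional variable of the first cell of depth \(0\) in \(\Gamma\) to choose a uniform element \(\xi_\Gamma\) of this group. Set \(\xi_\Gamma=0\) for inactive \(\Gamma\). The construction commutes with translations by \(L\Zd\), and has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The restriction of \(\sigma^\circ\) to \(b(x)\) is a function of the variables in \((x,0)^{+3}\).
\item\label{P2} \(\one_\Gamma\) and \(\xi_\Gamma\) are functions of the variables in \(\Gamma^{+3}\). The flip \(\xi_\Gamma\) vanishes outside of \(b(\overline{\supp\Gamma})\), and is constant on \(b(O)\) for each hole \(O\) of \(\supp\Gamma\).
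\item\label{P3} The sum \(\sigma=\sigma^\circ+\sum_\Gamma\xi_\Gamma\) is almost surely locally finite, and \(i+\sigma\) has the law of the unperturbed Potts measure with boundary condition \(i\).
\end{enumerate}
Property \ref{P1} holds by construction. Property \ref{P2} follows from Lemma~\ref{lem:local}, since the boundary of \(\xi_\Gamma\) lies in \(E(\Gamma_0^+)\). Local finiteness follows from \eqref{eq:danger}. Finally, a sum of independent uniform elements of subgroups of a finite abelian group is uniform on the subgroup they generate. Apply this to the restrictions to a finite set of sites. By Lemma~\ref{lem:generate}, given \(\omega\), the field \(\sigma\) assigns independent uniform spins to the finite clusters and \(0\) to the infinite one. This is the Edwards--Sokal coupling, whence \ref{P3}.

\section{The Associated Contour Model}\label{sec:contours}

Let \(\cB_L\) be the space of complex \(L\Zd\)-periodic interactions with finite norm. We choose a large constant \(\tau=\tau(d,q)\), then a small \(\theta=\theta(d,q)\), then a large \(L\), and finally a small \(r_0\). In this section \(\Phi\in\cB_L\) and \(\|\Phi\|<r_0\).

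\subsection*{Expansion of the Perturbation}
For a finite connected set \(A\) of sites, let \(\supp A\) be the \(3\)-neighbourhood of the set of blocks meeting \(A\). Covering \(A\) by a walk of \(2|A|\) steps shows that \(|\supp A|\leq C(d)(1+|A|/L)\). Such sets and animals are both called \emph{elements}. Their \emph{activities} are \(\lambda_A=2\|\Phi_A\|_\infty\) and \(\lambda_\Gamma=\theta^{|\Gamma|}\). The order in which the constants are chosen allows us to require that, for every block \(y\),
\begin{equation}\label{eq:small}
\sum_{a:\,y\in\supp a}\lambda_ae^{4\tau|\supp a|}\leq1.
\end{equation}
Summing over the families of elements whose supports have union \(X\), we get
\begin{equation}\label{eq:families}
\sum_{\text{families}}\prod_a\lambda_a\leq e^{-4\tau|X|}\prod_{a:\,\supp a\subset X}\big(1+\lambda_ae^{4\tau|\supp a|}\big)\leq e^{-3\tau|X|}.
\end{equation}

For a finite set \(\Lambda\) of blocks, put
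\[
\sigma^\Lambda=\sigma^\circ+\sum_{\supp\Gamma\subset\Lambda}\xi_\Gamma,\qquad H_\Lambda=\sum_{\supp A\subset\Lambda}\Phi_A .
\]
Expand the exponential, and apply inclusion-exclusion to the set of active animals:
\begin{equation}\label{eq:expand}
e^{H_\Lambda(i+\sigma^\Lambda)}=\sum_{\cA}\sum_{\cG'\subset\cG}(-1)^{|\cG\setminus\cG'|}\prod_{\Gamma\in\cG}\one_\Gamma\prod_{A\in\cA}(e^{\Phi_A}-1)\Big(i+\sigma^\circ+\sum_{\Gamma\in\cG'}\xi_\Gamma\Big).
\end{equation}
Here \(\cA\) and \(\cG\) run over the finite families of connected sets and of animals with supports in \(\Lambda\). Join two elements when their supports intersect. This divides \(\cA\cup\cG\) into \emph{classes}.

A \emph{contour} \(\gamma=(X,i,\ell)\) consists of a finite connected set \(X=X_\gamma\) of blocks, a \emph{type} \(i\in\Z_q\), and a label \(\ell(O)\in\Z_q\) for each hole \(O\) of \(X\). Its fill is \(\bar X\), and its \emph{volume} is \(|\bar X|\). To define its weight \(\rho(\gamma)\), take the terms of \eqref{eq:expand} that consist of a single class with total support \(X\). Multiply each by the indicator that \(i+\sum_{\cG'}\xi_\Gamma=\ell(O)\) on \(b(O)\) for all holes \(O\), and sum the expectations.

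Active animals are disjoint, and \(2\theta^{2|\Gamma|}\leq\lambda_\Gamma\) pays for the choice of \(\cG'\). By \eqref{eq:danger} and \eqref{eq:families}, \(\rho(\gamma)\) is holomorphic in \(\Phi\) and
\begin{equation}\label{eq:Peierls}
|\rho(\gamma)|\leq e^{-3\tau|X_\gamma|}.
\end{equation}
Only the square root of \eqref{eq:danger} was used. This will allow us to insert further events by the Cauchy--Schwarz inequality. The weights are translation invariant.

A family of contours with disjoint sets \(X_\gamma\) is \emph{\(i\)-admissible} if the type of each contour is the label of the innermost hole containing it, or \(i\) if there is no such hole. In the latter case the contour is \emph{external}. For any finite \(\Lambda\), let \(Z^i(\Lambda)\) be the sum of \(\prod\rho(\gamma)\) over the \(i\)-admissible families with all fills in \(\Lambda\). Then
\begin{equation}\label{eq:external}
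Z^i(\Lambda)=\sum\prod_\gamma\Big(\rho(\gamma)\prod_OZ^{\ell(O)}(O)\Big),
\end{equation}
where the sum is over families of contours of type \(i\) with disjoint fills in \(\Lambda\).

\begin{lemma}\label{lem:rep}
If \(\Lambda^c\) is connected, then \(Z^i(\Lambda)=\e\big[e^{H_\Lambda(i+\sigma^\Lambda)}\big]\).
\end{lemma}
\begin{proof}
For each class in a term of \eqref{eq:expand}, the sum of its flips in \(\cG'\) is constant on each hole of its support, by \ref{P2}. Split the term according to these constants. Once they are fixed, the other classes add a deterministic constant to the spins on the support of a given class. Its factor then depends only on the variables above its support. The expectation therefore factorizes, and the constants define an \(i\)-admissible family. Since \(\Lambda^c\) is connected, \(X\subset\Lambda\) implies \(\bar X\subset\Lambda\). All sums converge absolutely by \eqref{eq:small}.
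\end{proof}

\subsection*{Truncated Weights}
We now follow Zahradn\'ik's method \cite{Z84}, with complex weights and a smooth cut-off as in \cite{BI,BBCK}. We give the proof because our parameter space has infinite dimension.

Fix a smooth \(\chi:\R\to[0,1]\), equal to \(1\) on \((-\infty,1]\) and to \(0\) on \([2,\infty)\), with \(|\chi'|\leq2\). We define weights \(K(\gamma)\) by induction on the volume. Let \(\Xi_n^i\) and \(f_n^i\) be the partition function and the pressure of the hard-core gas of contours of type \(i\) and volume at most \(n\), with weights \(K\) (see Appendix~\ref{app}). In particular \(f^i_0=0\). For \(\gamma\) of type \(i\) and volume \(n+1\), set
\[
K(\gamma)=\chi^i_{n+1}\,\rho(\gamma)\prod_O\frac{Z^{\ell(O)}(O)}{\Xi_n^i(O)},\qquad
\chi^i_{n+1}=\prod_{k\in\Z_q}\chi\big((n+1)^{1/d}\re(f_n^k-f_n^i)\big).
\]
Iterating \eqref{eq:external} gives the following fact.
\begin{itemize}
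\item[(\(*\))] If \(\chi^i_1=\dots=\chi^i_m=1\), then the terms of \eqref{eq:external} in which all external contours have volume at most \(m\) add up to \(\Xi^i_m(\Lambda)\).
\end{itemize}
Write \(g_n=\max_i\re f_n^i\), \(\delta=r_0-\|\Phi\|\) and \(\epsilon_n=e^{-\tau n^\alpha/2}\). The symbol \(\mathrm D\) denotes the differential in \(\Phi\) over the reals.

\begin{lemma}\label{lem:PS}
The weights \(K(\gamma)\) are well defined and \(C^1\), and
\begin{equation}\label{eq:K}
|K(\gamma)|\leq e^{-\tau|X_\gamma|},\qquad\|\mathrm DK(\gamma)\|\leq\delta^{-1}e^{-\tau|X_\gamma|}.
\end{equation}
Moreover, for all \(i\) and \(|\Lambda|\leq n\),
\begin{equation}\label{eq:UBn}
|Z^i(\Lambda)|\leq e^{g_n|\Lambda|+2|\partial\Lambda|}.
\end{equation}
\end{lemma}
\begin{proof}
Assume \eqref{eq:K} for volumes up to \(n\). By Appendix~\ref{app}, \(|f_n^k|\leq1\), \(\|\mathrm Df_n^k\|\leq1/\delta\), and \(|f^k_n-f^k_{j-1}|\leq\epsilon_j\) for \(1\leq j\leq n\).

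We prove \eqref{eq:UBn} for this \(n\) by induction on \(|\Lambda|\). Let \(m\) be the largest integer in \([0,n]\) with \((g_n-\re f^i_n)m^{1/d}\leq1/2\). As \(2\epsilon_jj^{1/d}<1/2\), we have \(\chi^i_j=1\) for \(j\leq m\). If \(m=n\), then \(Z^i(\Lambda)=\Xi^i_n(\Lambda)\), and \eqref{eq:CE2} gives the bound. Otherwise,
\[
a:=g_n-\re f^i_m\geq\tfrac12(m+1)^{-1/d}-\epsilon_{m+1}\geq\epsilon_{m+1}.
\]
In \eqref{eq:external}, fix the external contours of volume larger than \(m\), and let \(W\) be the complement of their fills in \(\Lambda\). By (\(*\)), the other contours contribute \(\Xi^i_m(W)\). Use \eqref{eq:CE2} for this factor, the induction hypothesis in the holes, and \eqref{eq:iso} and \eqref{eq:Peierls}. We obtain
\[
|Z^i(\Lambda)|\leq e^{g_n|\Lambda|+|\partial\Lambda|}\sum e^{-a|W|}\prod_\gamma e^{-2\tau|X_\gamma|},
\]
the sum being over the fixed families. Let \(\tilde\Xi\) and \(\tilde f\) refer to the gas of contours of type \(i\) and volume larger than \(m\), with weights \(e^{-\tau|X_\gamma|}\). Then \(0\leq\tilde f\leq\epsilon_{m+1}\leq a\), and \(e^{\tilde f|\bar X|}\leq e^{\tau|X|}\prod_O\tilde\Xi(O)\) by \eqref{eq:CE2}. So the last sum is at most
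\[
e^{-\tilde f|\Lambda|}\sum\prod_\gamma\Big(e^{-\tau|X_\gamma|}\prod_O\tilde\Xi(O)\Big)=e^{-\tilde f|\Lambda|}\,\tilde\Xi(\Lambda)\leq e^{|\partial\Lambda|}.
\]
This proves \eqref{eq:UBn}. On the ball of radius \(\delta/(2|\Lambda|)\) around \(\Phi\), the function \(g_n\) differs from \(g_n(\Phi)\) by at most \(1/|\Lambda|\). Since \(Z^i(\Lambda)\) is holomorphic, Cauchy's estimate gives
\begin{equation}\label{eq:DZ}
\|\mathrm DZ^i(\Lambda)\|\leq2e\,\delta^{-1}|\Lambda|\,e^{g_n|\Lambda|+2|\partial\Lambda|}.
\end{equation}

Now let \(\gamma=(X,i,\ell)\) have volume \(n+1\). On the support of \(\chi^i_{n+1}\) we have \(g_n-\re f^i_n\leq2(n+1)^{-1/d}\). By \eqref{eq:UBn}, \eqref{eq:CE2} and \eqref{eq:iso}, the product over holes in \(K(\gamma)\) is at most \(\exp((2+3^{d+1})|X|)\). This gives the first bound in \eqref{eq:K}. For the second, use the product rule with \eqref{eq:DZ} and
\[
\delta\|\mathrm D\rho(\gamma)\|\leq e^{-3\tau|X|},\quad\delta\|\mathrm D\log\Xi^i_n(O)\|\leq2|O|,\quad\delta\|\mathrm D\chi^i_{n+1}\|\leq4q(n+1)^{1/d}.
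\]
The additional factor is at most \(Cq(n+1)\leq Cq|X|^2\), and is absorbed since \(\tau\) is large.
\end{proof}

Thus \(f^i=\lim_nf^i_n\) is \(C^1\), and it commutes with complex conjugation. With \(g=\max_i\re f^i\), we have for all \(i\) and all finite \(\Lambda\)
\begin{equation}\label{eq:UB}
|Z^i(\Lambda)|\leq e^{g|\Lambda|+2|\partial\Lambda|}.
\end{equation}
Call \(i\) \emph{stable} at \(\Phi\) if \(\re f^i=g\) there. In that case \(j^{1/d}\re(f^k_{j-1}-f^i_{j-1})\leq2\epsilon_jj^{1/d}<1\) for all \(j,k\). Hence each \(\chi^i_j\) equals \(1\) in some neighbourhood of \(\Phi\). By (\(*\)) and \eqref{eq:CE2}, at such a point,
\begin{equation}\label{eq:stable}
\big|\log Z^i(\Lambda)-f^i|\Lambda|\big|\leq|\partial\Lambda|,\qquad\big\|\mathrm D\log Z^i(\Lambda)-|\Lambda|\,\mathrm Df^i\big\|\leq|\partial\Lambda|/\delta.
\end{equation}
In particular, \emph{\(\mathrm Df^i\) is complex linear wherever \(i\) is stable}.

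\section{Concluding the Proof of Theorem~\ref{thm:analytic}}\label{sec:conclusion}

\subsection{Identification of the Pressure}

The field \(\sigma^\Lambda\) lacks some of the flips of \(\sigma\), so we must still relate \(g\) to \(\psi\).

\begin{lemma}\label{lem:pressure}
For real \(\Phi\in\cB_L\) with \(\|\Phi\|<r_0\), one has \(\psi(\Phi)=\psi(0)+L^{-d}g(\Phi)\).
\end{lemma}
\begin{proof}
Let \(\Lambda\) be a growing cube. By \ref{P3} and the Gibbs property, \(|\Lambda|^{-1}\log\e[e^{H_\Lambda(\sigma)}]\) tends to \(L^d(\psi(\Phi)-\psi(0))\). Call an animal \emph{crossing} if its support meets both \(\Lambda\) and \(\Lambda^c\). We claim that for any finite family \(\cD\) of disjoint crossing animals, any \(i\) and any \(k\in\{0,1\}\),
\begin{equation}\label{eq:crossing}
\e\Big[\prod_{\Gamma\in\cD}\one_\Gamma\,\exp H_\Lambda\Big(i+\sigma^\Lambda+k\sum_{\Gamma\in\cD}\xi_\Gamma\Big)\Big]\leq e^{g|\Lambda|+2|\partial\Lambda|}\prod_{\Gamma\in\cD}(\theta/e)^{|\Gamma|}.
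\end{equation}
Expand as in \eqref{eq:expand}. Let \(S\) be the union of the supports in \(\cD\), and let \(X_1,\dots,X_m\) be the supports of the classes meeting \(S\). Condition on the variables above \(S'=S\cup X_1\cup\dots\cup X_m\). Each component \(W\) of \(\Lambda\setminus S'\) has a connected complement, and the flips of \(\cD\) and of these classes are constant on \(b(W)\). By Lemma~\ref{lem:rep}, the remaining classes contribute \(\prod_WZ^{i_W}(W)\), for some labels \(i_W\). By \eqref{eq:UB}, this is at most \(\exp(g|\Lambda|+2|\partial\Lambda|+3^{d+1}|S'|)\). By Cauchy--Schwarz, \eqref{eq:danger} and \eqref{eq:families}, the other factors have total absolute expectation at most \(\prod_\cD\theta^{2|\Gamma|}\prod_je^{-3\tau|X_j|}\). The sum over the \(X_j\) costs at most \(e^{|S|}\). Since \(|S|\leq7^d\sum_\cD|\Gamma|\) and \(\theta\) is small, \eqref{eq:crossing} follows.

The support of a crossing animal meets \(\partial\Lambda\), so \(\sum_\cD\prod_{\Gamma\in\cD}\theta^{|\Gamma|}\leq e^{|\partial\Lambda|}\) by \eqref{eq:small}. Let \(\cD_*\) be the family of all active crossing animals. On \(b(\Lambda)\), the fields \(\sigma\) and \(\sigma^\Lambda+\sum_{\cD_*}\xi_\Gamma\) differ by a constant. The integrands in \eqref{eq:crossing} are non-negative, so the case \(k=1\) gives
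\[
\e[e^{H_\Lambda(\sigma)}]\leq q\,e^{g|\Lambda|+3|\partial\Lambda|}.
\]

For the lower bound, take a stable \(i\), so that \(Z^i(\Lambda)\geq e^{g|\Lambda|-|\partial\Lambda|}\). By the case \(k=0\), the event \(\sum_{\cD_*}|\Gamma|>5|\partial\Lambda|\) contributes at most \(e^{g|\Lambda|-2|\partial\Lambda|}\) to \(Z^i(\Lambda)\). Outside of this event, \(i+\sigma^\Lambda=\sigma+s\) on \(b(\Lambda)\), for a function \(s\) that changes across \(O(|\partial\Lambda|)\) edges. There are \(e^{o(|\Lambda|)}\) such functions. Adding one of them changes the Potts probability of any configuration in \(b(\Lambda)\) by a factor \(e^{O(|\partial\Lambda|)}\). Hence \(Z^i(\Lambda)\leq e^{o(|\Lambda|)}\e[e^{H_\Lambda(\sigma)}]\).
\end{proof}

\subsection{The Ergodic Gibbs Measures}

Set \(\psi_i=\psi(0)+L^{-d}f^i\), so that \(\psi=\max_i\psi_i\) at real points. At \(\Phi=0\) the weights are invariant under adding a constant to all types and labels, so every \(i\) is stable. Let \(\Psi_j\) be the field \(\sum_v\one_{\sigma_v=j}\). By \eqref{eq:stable}, Lemma~\ref{lem:rep} and \ref{P3},
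\begin{equation}\label{eq:matrix}
\mathrm D\psi_i(0)\Psi_j=\p(i+\sigma_0=j)=\frac{1-m}{q}+m\one_{i=j},\qquad m=\phi(0\leftrightarrow\infty)>0.
\end{equation}
This matrix is invertible. Let \(\cU\) be a ball around \(0\) in \(\cB\) on which \((\mathrm D\psi_i(\Phi)\Psi_j)_{i,j}\) stays invertible. The map \((\psi_i)_i\) is then a submersion, and its coordinates agree at \(0\). So every \(\cM_I\) is non-empty.

We use the variational principle \cite[Chapters 15 and 16]{Georgii}: the translation invariant Gibbs measures of \(\Phi\) are in affine bijection with the tangent functionals to \(\psi\) at \(\Phi\), a measure \(\mu\) corresponding to \(\Psi\mapsto\sum_{A\ni0}\mu(\Psi_A)/|A|\). It applies to \(\cB\), since \(\psi\) is Lipschitz on the usual space of absolutely summable potentials, in which finite range potentials are dense.

At \(\Phi\in\cM_I\), the tangent functionals form the convex hull of the linearly independent functionals \(\mathrm D\psi_i(\Phi)\), \(i\in I\). Its extreme points correspond to the ergodic Gibbs measures \(\mu^i_\Phi\). This proves (b). The same argument in \(\cB_L\), with blocks as spins, shows that for \(\Phi\in\cM_{\{i\}}\) the measure \(\mu^i_\Phi\) is the only \(L\Zd\)-periodic Gibbs measure, and that it represents \(\mathrm D\psi_i(\Phi)\) on periodic interactions.

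\subsection{Analyticity of the Strata, the Pressure and the Local Observables}

We work in the complexification of \(\cB\). Fix \(\Phi_0\in\cM_I\) and \(i_0\in I\), and let \(\Delta=(f^i-f^{i_0})_{i\in I\setminus\{i_0\}}\). The differential \(\mathrm D\Delta(\Phi_0)\) is complex linear and surjective, and commutes with conjugation. By the real implicit function theorem, near \(\Phi_0\) the set \(\{\Delta=0\}\) is the graph of a \(C^1\) map, from the kernel of \(\mathrm D\Delta(\Phi_0)\) to the complexification of a real complement of this kernel.

Near \(\Phi_0\) we have \(\re f^j<\re f^{i_0}\) for \(j\notin I\). So all \(i\in I\) are stable at every point of the graph, and \(\mathrm D\Delta\) is complex linear there. The implicit function thus has a complex linear differential, which means that it is holomorphic. It commutes with conjugation, and the real points of its graph form \(\cM_I\) near \(\Phi_0\). This proves (a).

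By \eqref{eq:stable}, the restrictions of \(f^i\) and \(\mathrm Df^i\) to the graph are, for \(i\in I\), uniform limits of the holomorphic functions \(|\Lambda|^{-1}\log Z^i(\Lambda)\) and \(|\Lambda|^{-1}\mathrm DZ^i(\Lambda)/Z^i(\Lambda)\). They are therefore holomorphic. For a local function \(G\), let \(\Psi\) be the interaction made of its translates. Then \(\mu^i_\Phi(G)=\mathrm D\psi_i(\Phi)\Psi\), and (c) follows.\qed

\section{Exponential Relaxation in the One-Phase Regions}\label{sec:relax}

\begin{theorem}\label{thm:relax}
Every \(\Phi\in\cM_{\{i\}}\) of finite range is ratio weak mixing.
\end{theorem}

We fix such a \(\Phi\), of range at most \(R\geq1\), and take \(i=0\) to lighten notation. Write \(\mu=\mu^0_\Phi\). Constants may now depend on \(\Phi\) and \(L\). For a cube \(\Lambda\) of blocks, let
\[
d\Q=Z^0(\Lambda)^{-1}e^{H_\Lambda(\sigma^\Lambda)}\,d\p .
\]
Under \(\Q\), the spins are those of \(\sigma^\Lambda\). A cell is \emph{inner} if its \(3\)-neighbourhood lies above \(\Lambda\). From now on, animals consist of inner cells. All estimates are uniform in \(\Lambda\).

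The contour weights have signs, so contours are not events on which we could condition. We will condition on a random set of the variables \(U_z\) instead.

\subsection*{Defects}
Take the union of the supports of all animals made of dangerous cells, and call its connected components \emph{defects}.

\begin{lemma}\label{lem:defects}
For disjoint connected \(Y_1,\dots,Y_m\subset\Lambda\),
\[
\Q(Y_1,\dots,Y_m\text{ are defects})\leq\prod_je^{-\tau|Y_j|}.
\]
\end{lemma}
\begin{proof}
If \(Y\) is a defect, it is the union of the supports of a family of disjoint animals made of dangerous cells. The latter event depends only on the variables above \(Y\). By \eqref{eq:danger} and \eqref{eq:families}, its \(\p\)-probability is at most \(e^{-12\tau|Y|}\). Multiply \eqref{eq:expand} by the indicators of these \(m\) events, and treat them as compulsory elements with supports \(Y_j\). By Cauchy--Schwarz and the computation \eqref{eq:families}, the weight of a contour is now bounded by \(e^{-3\tau|X_\gamma|}\prod_{Y_j\subset X_\gamma}e^{-2\tau|Y_j|}\).

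Call a contour \emph{marked} if its fill contains some \(Y_j\). Fix the marked contours. Let \(S\) be the union of their sets \(X_\gamma\), and \(S'\) the union of their fills. Unmarked contours have their usual weights and do not surround marked ones. They contribute \(Z^0(\Lambda\setminus S')\) and a factor \(Z^{i_W}(W)\) for each component \(W\) of \(S'\setminus S\). By \eqref{eq:UB}, the product of the latter factors is at most \(\exp(g|S'|+3^{d+1}|S|)\).

In \(\log Z^0(\Lambda)-\log Z^0(\Lambda\setminus S')-\log Z^0(S')\), only clusters whose fill meets \(S\) remain. By \eqref{eq:CE1} and \eqref{eq:stable},
\[
Z^0(\Lambda\setminus S')/Z^0(\Lambda)\leq e^{-g|S'|+2|S|}.
\]
The probability is therefore at most \(\prod_je^{-2\tau|Y_j|}\) times the sum of \(\prod_\gamma e^{-2\tau|X_\gamma|}\) over marked families. The fill of each marked contour contains one of \(m\) given blocks, so this sum is at most \(e^m\).
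\end{proof}

For a set \(X\) of blocks, let \(T(X,r)\) be the total size of the defects \(Y\) with \(|Y|\geq r\) and \(\bar Y\cap X^{+3}\neq\varnothing\). Summing the bound of Lemma~\ref{lem:defects} gives
\begin{equation}\label{eq:T}
\Q(T(X,r)>0)\leq C|X|e^{-r},\qquad\Q\big[e^{T(X,r)}\big]\leq\exp(C|X|e^{-r}).
\end{equation}

\subsection*{Exploration and Decoupling}
Let \(X^{+3}\subset\Lambda\). We build a set \(D\) of revealed cells, starting from \((X\times\{0\})^{+3}\). A cell \(z\) is \emph{settled} if \(z^{+3}\subset D\), and an animal is settled if all its cells are. Let \(F\) be the union of the projection of \(D\) and of the filled supports of the settled active animals. It is determined by \((D,U_D)\). Repeat the following steps as long as possible, always making the first available choice in a fixed order.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If an unsettled inner cell \(z\) has \(\p(z\text{ bad}\mid U_D)>\sqrt{\pi_L}\), add \(z^{+3}\) to \(D\).
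\item\label{E2} Otherwise, if the filled support of an unsettled active animal \(\Gamma\) meets \(F\), add \(\Gamma^{+3}\) to \(D\).
\end{enumerate}
In \ref{E1}, the current set \(D\) is treated as deterministic. This rule is borrowed from Beck's algorithm for the Lov\'asz local lemma \cite{Beck}.

A cell chosen in \ref{E1} is dangerous. It lies within distance \(5\) of \(X\times\{0\}\) or of a cell chosen earlier in \ref{E1} or \ref{E2}. So all chosen cells belong to animals made of dangerous cells, and the procedure stops almost surely. The fills of two defects are nested or disjoint. By induction on the steps,
\begin{equation}\label{eq:F}
F\subset X^{+3}\cup\bigcup\{\bar Y:\ Y\text{ a defect},\ \bar Y\cap X^{+3}\neq\varnothing\}.
\end{equation}

The final pair \(\varpi=(D,U_D)\) is the \emph{outcome}. By \ref{P1} and \ref{P2}, it determines the spins in \(b(X)\). We record two facts.

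First, at the end an active animal with one settled cell is settled. Indeed, a bad inner neighbour of a settled cell is bad with conditional probability \(1\), and hence is settled by \ref{E1}.

Second, a possible outcome \((D,u)\) occurs if and only if \(U_D=u\) and no unsettled active animal has a filled support meeting \(F\). The condition is clearly necessary. For two realizations satisfying it, the active animals whose filled supports meet the final set \(F\) are the same. The procedure therefore makes the same choices for both.

\begin{lemma}\label{lem:decouple}
Let \(\varpi\) be an outcome, let \(r\geq5\), and let \(X'\) be a set of blocks with \((X')^{+3}\subset\Lambda\) and \(\dist(X',F)\geq3r\). Then
\[
\|\Q(\,\cdot\mid\varpi)-\Q\|_{b(X')}\leq C|X'|e^{-r}.
\]
Moreover, the law of the spins under \(\Q\) converges to \(\mu\) as \(\Lambda\uparrow\Zd\).
\end{lemma}
\begin{proof}
Let \(\p_\varpi\) be the product measure in which \(U_D\) is frozen. Call an animal \emph{forbidden} if it consists of unsettled cells and its filled support meets \(F\). By the two facts above, the law of the outcome under \(\Q\) has density \(Z_\varpi/Z^0(\Lambda)\) with respect to \(\sum_D\p(U_D\in du)\) on the possible outcomes, where
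\[
Z_\varpi=\e_\varpi\Big[\prod_{\Gamma\text{ forbidden}}(1-\one_\Gamma)\,\exp H_\Lambda\Big(\sigma^\circ+s+\sum_{\overline{\supp\Gamma}\,\cap F=\varnothing}\xi_\Gamma\Big)\Big].
\]
Here \(s\) is the sum of the flips of the settled animals. It is fixed, and vanishes outside of \(b(F)\).

Expand as in \eqref{eq:expand}. The forbidden animals are additional elements, with factor \(-\one_\Gamma\) and no flip. By \ref{E1}, a set \(S\) of unsettled inner cells is entirely bad with \(\p_\varpi\)-probability at most \(\theta^{4|S|}\). We thus obtain contour weights \(\rho_\varpi\) that satisfy \eqref{eq:Peierls}, and that equal \(\rho\) for contours whose fill avoids \(F\).

Consider a contour of type \(0\) with non-zero weight, and a hole \(O\) with \(\ell(O)\neq0\). Then \(O\) lies in the filled support of an animal that carries a flip. Hence \(O\) avoids \(F\), and the weights inside \(O\) are unchanged. It follows that \(Z_\varpi\) is the partition function of the hard-core gas of contours of type \(0\) with weights
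\[
K_\varpi(\gamma)=\rho_\varpi(\gamma)\prod_{O:\,\ell(O)\neq0}\frac{Z^{\ell(O)}(O)}{Z^0(O)}.
\]
By \eqref{eq:UB} and \eqref{eq:stable}, \(|K_\varpi(\gamma)|\leq e^{-\tau|X_\gamma|}\). Also \(K_\varpi(\gamma)=K(\gamma)\) if \(\bar X_\gamma\) avoids \(F\).

Now explore separately from \(X'\), with outcome \(\varpi'\) and set \(F'\). By \eqref{eq:F} and \eqref{eq:T}, \(F'\subset(X')^{+r}\) with \(\Q\)-probability at least \(1-C|X'|e^{-r}\). For such \(\varpi'\) we have \(\dist(F,F')\geq2r\). The pair \((\varpi,\varpi')\) then has density \(Z_{\varpi\varpi'}/Z^0(\Lambda)\), where \(Z_{\varpi\varpi'}\) is defined and expanded as above with \(D\cup D'\) and \(F\cup F'\). In
\[
\log Z_{\varpi\varpi'}-\log Z_\varpi-\log Z_{\varpi'}+\log Z^0(\Lambda),
\]
a cluster cancels unless its fill meets both \(F\) and \(F'\). By \eqref{eq:CE1}, this expression is at most \(4|F'|e^{-\tau r}\leq C|X'|e^{-r}\) in absolute value. So conditioning on \(\varpi\) multiplies the density of these outcomes \(\varpi'\) by at least \(1-C|X'|e^{-r}\). This proves the first claim.

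By \eqref{eq:CE1} again, \(\log(Z_\varpi/Z^0(\Lambda))\) is bounded and converges along any sequence of cubes exhausting \(\Zd\), uniformly over the outcomes with \(F\) in a given finite set. The sets \(F\) are tight by \eqref{eq:F} and \eqref{eq:T}. So the law of the spins has a limit that does not depend on the sequence, and is thus \(L\Zd\)-periodic. By \eqref{eq:stable}, it represents \(\mathrm D\psi_0(\Phi)\) on periodic interactions. It therefore equals \(\mu\).
\end{proof}

Averaging over \(\varpi\) and using \eqref{eq:F} and \eqref{eq:T}, we obtain mixing under a \emph{typical} conditioning. For finite sets of sites \(S\) and \(S'\),
\begin{equation}\label{eq:typical}
\mu\big[\|\mu(\,\cdot\mid\sigma_S)-\mu\|_{S'}\big]\leq C(|S|+|S'|)e^{-c\dist(S,S')}.
\end{equation}

\subsection*{Arbitrary Boundary Conditions}
A boundary condition may change probabilities by a factor \(e^{CN^{d-1}}\). We reduce the exponent in steps, each time passing to a shell that meets few defects. A related use of successive small cuts appears in \cite[Section 6]{Ott1}.

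Fix \(a\in(0,1)\). Let \(V=B_N\setminus B_{aN}\) and \(\nu=\mu^\eta_{V,\Phi}\). The bounds below are uniform in \(\eta\). Put
\[
V_j=\{v\in V:\dist(v,V^c)>j\},\qquad S_j=V_j\setminus V_{j+R},\qquad\Delta_j(H)=\max_E\big(\nu(E)-e^H\mu(E)\big),
\]
where \(H\geq0\) and \(E\) ranges over the events that depend on the spins in \(V_j\). The quantity \(\Delta_j(H)\) is non-increasing in \(j\) and in \(H\). Given the spins in the shell \(S_j\), the measures \(\nu\) and \(\mu\) agree in \(V_{j+R}\). So the maximum can be restricted to events depending on \(S_j\).

\begin{lemma}\label{lem:first}
For every \(\varepsilon>0\) and all large \(N\), \(\Delta_{\lceil\varepsilon N\rceil}(\varepsilon N^{d-1})\leq\varepsilon\).
\end{lemma}
\begin{proof}
For a cube \(P\) of side \(M>R^2\), let \(P'\) and \(P''\) be the sets of its sites at distance more than \(R\) and more than \(\sqrt M\) from \(P^c\). Let \(t_P(\sigma)=\|\mu^\sigma_{P',\Phi}-\mu\|_{P''}\), a local function. By \eqref{eq:typical}, \(t(M):=\mu(t_P)\to0\) as \(M\to\infty\).

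Any limit point, as \(N\to\infty\), of the spatial averages of \(\nu\) over \(V\) is a translation invariant Gibbs measure, hence is \(\mu\). So the average of \(\nu(t_P)\) over the cubes \(P\subset V\) tends to \(t(M)\). Choose a tiling of \(\Zd\) by such cubes for which the average over the tiles in \(V\) is at most \(t(M)+o(1)\).

Couple \(\nu\) and \(\mu\) as follows. Sample the spins outside of the sets \(P'\) of these tiles independently. The tiles are then conditionally independent under both measures, and we couple the spins in each \(P''\) optimally. The expected number of disagreements in \(V\) is at most \((2t(M)+CM^{-1/2}+o(1))|V|\). For any given \(\varepsilon'>0\), this is less than \(\varepsilon'N^d\) if \(M\), and then \(N\), is large.

Hence some shell \(S_k\), with \(k+R\leq\varepsilon N\), has at most \(C\varepsilon'N^{d-1}/\varepsilon\) disagreements on average. Changing \(n\) boundary spins changes the Gibbs probabilities in \(V_{k+R}\) by a factor at most \(e^{Cn}\). By Markov's inequality, \(\Delta_{k+R}(\varepsilon N^{d-1})\leq C\varepsilon'/\varepsilon^2\). Take \(\varepsilon'\) small.
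\end{proof}

\begin{lemma}\label{lem:step}
Let \(r=\lceil\log^2N\rceil\). For \(N\) large, all integers \(j\geq0\) and \(w\geq\sqrt N\), and all \(H\geq r^{d^2}\) and \(H'>0\),
\[
\Delta_{j+w}(H')\leq\Delta_j(H)+\frac{CH^{1/\alpha}}{wH'}+\frac1N .
\]
\end{lemma}
\begin{proof}
Let \(G\) be the minimum of \(e^H\) and of the density of \(\nu\) with respect to \(\mu\) on \(S_j\). Then \(\mu(G)\leq1\) and, for events \(E\) in \(V_j\),
\begin{equation}\label{eq:G}
\nu(E)\leq\Delta_j(H)+\mu(G\one_E)=\Delta_j(H)+\lim_\Lambda\Q[G\one_E].
\end{equation}
Explore from the set \(X\) of blocks meeting \(S_j\), so that \(G\) is a function of the outcome. Write \(T=T(X,r)\). By \eqref{eq:T}, \(\Q[G\one_{T>2H}]\leq2e^{-H}\).

Choose at least \(cw\) indices \(k\in[j+w/2,j+w]\), spaced by \(R\), so that the shells \(S_k\) are disjoint. Let \(n_k\) be the number of sites of \(S_k\) whose block is within distance \(3r\) of \(F\). In \eqref{eq:F}, the set \(X^{+3}\) and the defects of size less than \(r\) are too far from these shells to contribute. So when \(T\leq2H\), \eqref{eq:iso} gives
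\[
\sum_kn_k\leq C(T^{1/\alpha}+r^dT)\leq CH^{1/\alpha}.
\]
Let \(e^{-C_0}\) be a lower bound for the conditional \(\mu\)-probability of a spin value, given all other spins. By Markov's inequality, some \(k\) satisfies
\[
\Q\big[G\one_{C_0n_k>H'}\big]\leq2e^{-H}+\Q[G]\,\frac{CH^{1/\alpha}}{wH'} .
\]
We pass to a sequence of cubes \(\Lambda\) along which \(k\) is constant.

Let \(E\) depend on \(S_k\), and let \(\varpi\) be an outcome with \(C_0n_k\leq H'\). Let \(E'\) be the event that the spins agree with some configuration of \(E\) outside of the \(n_k\) exceptional sites. By Lemma~\ref{lem:decouple},
\[
\Q(E\mid\varpi)\leq\Q(E'\mid\varpi)\leq\Q(E')+CN^de^{-r}.
\]
For fixed \(N\) there are finitely many possible \(E'\), and \(\Q(E')\to\mu(E')\leq e^{H'}\mu(E)\). Insert these bounds in \eqref{eq:G}. For large \(N\) we have \(2e^{-H}+CN^de^{-r}\leq1/N\). We obtain the claimed bound for \(\Delta_k(H')\), and hence for \(\Delta_{j+w}(H')\).
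\end{proof}

\begin{lemma}\label{lem:annulus}
For every \(c>0\), \(\|\nu-\mu\|_{V_{cN}}\to0\) as \(N\to\infty\), uniformly in \(\eta\).
\end{lemma}
\begin{proof}
Let \(\varepsilon<1/2\) and \(s=1/(3(d-1))\). Set
\[
x_0=\varepsilon,\qquad x_{k+1}=x_k^{1+s},\qquad H_k=x_kN^{d-1},\qquad w_k=\lceil x_k^sN\rceil .
\]
Start from Lemma~\ref{lem:first}. As long as \(H_k\geq r^{d^2}\), apply Lemma~\ref{lem:step} with \((H,H',w)=(H_k,H_{k+1},w_k)\); in this range \(w_k\geq N^{2/3}\). This step adds an error of at most \(Cx_k^s+1/N\). There are \(O(\log\log N)\) steps, and \(\sum_kx_k^s\leq C\varepsilon^s\). Make one last step with \(H=r^{d^2}\), \(H'=\varepsilon\) and \(w=\lceil\sqrt N\rceil\), whose error is \(o(1)\).

We get \(\Delta_j(\varepsilon)\leq C\varepsilon^s+o(1)\) for some \(j\leq C\varepsilon^sN\). Since \(\|\nu-\mu\|_{V_j}\leq\Delta_j(\varepsilon)+e^\varepsilon-1\) and \(\varepsilon\) is arbitrary, the lemma follows.
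\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
We pass from total variation to ratios through a separating shell, in the spirit of \cite{Alexander}. Let \(\eta\) be a configuration on \(B_{N+R}\setminus B_N\), and \(\zeta\) one on \(B_{aN}\). Put \(N_k=aN+k(1-a)N/4\) and \(S=B_{N_2+R}\setminus B_{N_2}\). For each configuration \(s\) on \(S\), the Markov property gives
\begin{equation}\label{eq:three}
\frac{\mu(\eta,\zeta)}{\mu(\eta)\mu(\zeta)}=\frac{\mu(s\mid\eta)}{\mu(s)}\cdot\frac{\mu(s\mid\zeta)}{\mu(s)}\cdot\Big(\frac{\mu(s\mid\eta,\zeta)}{\mu(s)}\Big)^{-1}.
\end{equation}
Let \(t_N=\max_{\eta,\zeta}\|\mu(\,\cdot\mid\eta,\zeta)-\mu\|_S\). Each of the three fractions on the right is within \(2t_N\) of \(1\) in \(L^1(\mu)\). So for some \(s\), all three are within \(6t_N\) of \(1\). By Lemma~\ref{lem:annulus}, \(t_N\to0\). The left side of \eqref{eq:three} is therefore \(1+O(t_N)\). In particular, for every \(a\) it lies in \([1/2,2]\) when \(N\) is large.

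Apply this to the three pairs of radii \((aN,N)\), \((aN,N_1)\) and \((N_3,N)\). It shows that on \(W=B_{N_3}\setminus B_{N_1}\), the density of \(\mu(\,\cdot\mid\eta,\zeta)\) with respect to \(\mu\) is at most \(8\). This density depends only on the set \(S'\) of sites of \(W\) within distance \(R\) of \(W^c\). By \eqref{eq:typical},
\[
t_N\leq8\,\mu\big[\|\mu(\,\cdot\mid\sigma_{S'})-\mu\|_S\big]\leq Ce^{-cN}.
\]
The left side of \eqref{eq:three} equals \(\mu^\eta_{B_N,\Phi}(\zeta)/\mu(\zeta)\), so this ratio is \(1+O(e^{-cN})\), uniformly in \(\eta\) and \(\zeta\).
\end{proof}

\appendix

\section{Cluster Expansion}\label{app}

\subsection*{The Framework}
Let contours have complex weights with \(|K(\gamma)|\leq e^{-\tau|X_\gamma|}\). For a finite set \(\Lambda\), the partition function \(\Xi(\Lambda)\) of the hard-core gas is the sum of \(\prod K(\gamma)\) over the families with disjoint sets \(X_\gamma\) and with fills in \(\Lambda\). A \emph{cluster} is a sequence \(\cC=(\gamma_1,\dots,\gamma_n)\) whose sets \(X_{\gamma_j}\) have a connected intersection graph. Its size is \(\|\cC\|=\sum_j|X_{\gamma_j}|\), and its fill is \(\bar\cC=\bigcup_j\bar X_{\gamma_j}\). The fill is connected and has diameter at most \(\|\cC\|\). Put
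\[
\varphi(\cC)=\frac1{n!}\sum_G(-1)^{|E(G)|}\prod_jK(\gamma_j),
\]
where \(G\) runs over the connected spanning subgraphs of the intersection graph.

\subsection*{Convergence}
At most \(C(d,q)^n\) contours with \(|X_\gamma|=n\) have a given block in their fill. For \(\tau\) large, the criterion of \cite[Theorem 5.4]{FV} therefore holds for the weights \(e^{-\tau|X_\gamma|/2}\), with the function \(|X_\gamma|\). It gives \(\Xi(\Lambda)=\exp\sum_{\bar\cC\subset\Lambda}\varphi(\cC)\) and, for every block \(y\),
\begin{equation}\label{eq:CE1}
\sum_{\cC:\,y\in\bar\cC}|\varphi(\cC)|\,e^{\tau\|\cC\|/2}\leq1.
\end{equation}

\subsection*{The Pressure of the Gas}
For translation invariant weights, set \(f=\sum_{\bar\cC\ni0}\varphi(\cC)/|\bar\cC|\). Only clusters whose fill meets \(\partial\Lambda\) contribute to \(\log\Xi(\Lambda)-f|\Lambda|\). Hence
\begin{equation}\label{eq:CE2}
|f|\leq1,\qquad\big|\log\Xi(\Lambda)-f|\Lambda|\big|\leq|\partial\Lambda|.
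\end{equation}
By \eqref{eq:iso} and \eqref{eq:CE1}, discarding contours of volume at least \(n\) changes \(f\) by at most \(e^{-\tau n^\alpha/2}\).

Suppose finally that the weights are \(C^1\) in a parameter, with \(\|\mathrm DK(\gamma)\|\leq Me^{-\tau|X_\gamma|}\) and \(M\) locally bounded. Differentiating a cluster multiplies its bound by at most \(M\|\cC\|\). By \eqref{eq:CE1} for the weights \(e^{-\tau|X_\gamma|}\), the differentiated series converge locally uniformly. So \(f\) is \(C^1\), and \eqref{eq:CE2} holds for the differentials with both right sides multiplied by \(M\).

\begin{thebibliography}{99}

\bibitem{Alexander} K.~S. Alexander. On weak mixing in lattice models. \emph{Probab. Theory Related Fields} 110 (1998).

\bibitem{Beck} J.~Beck. An algorithmic approach to the Lov\'asz local lemma. I. \emph{Random Structures Algorithms} 2 (1991).

\bibitem{BD} V.~Beffara and H.~Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for \(q\geq1\). \emph{Probab. Theory Related Fields} 153 (2012).

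\bibitem{BBCK} M.~Biskup, C.~Borgs, J.~T. Chayes and R.~Koteck\'y. Partition function zeros at first-order phase transitions: Pirogov--Sinai theory. \emph{J. Stat. Phys.} 116 (2004).

\bibitem{Bodineau} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132 (2005).

\bibitem{BI} C.~Borgs and J.~Z. Imbrie. A unified approach to phase diagrams in field theory and statistical mechanics. \emph{Comm. Math. Phys.} 123 (1989).

\bibitem{CD} N.~Crawford and W.~De Roeck. Stability of the uniqueness regime for ferromagnetic Glauber dynamics under non-equilibrium perturbations. arXiv:1612.02620.

\bibitem{DG} L.~D'Alimonte and L.~Gassmann. Uniform analyticity of local observables in FK-percolation and analyticity of the Ising spontaneous magnetisation. arXiv:2604.18558.

\bibitem{DGR} H.~Duminil-Copin, S.~Goswami and A.~Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374 (2020).

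\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).

\bibitem{FP} S.~Friedli and C.-E. Pfister. On the singularity of the free energy at a first order phase transition. \emph{Comm. Math. Phys.} 245 (2004).

\bibitem{FV} S.~Friedli and Y.~Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem{Georgii} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. Second edition, De Gruyter, 2011.

\bibitem{Grimmett} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{HS} M.~Harel and Y.~Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. \emph{Electron. J. Probab.} 27 (2022).

\bibitem{Isakov} S.~N. Isakov. Nonanalytic features of the first order phase transition in the Ising model. \emph{Comm. Math. Phys.} 95 (1984).

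\bibitem{JL} J.~Jiang and S.~Lang. Phase transition in the antiferromagnetic Ising model with external field. arXiv:2610.05184.

\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161 (1994).

\bibitem{Mar} D.~G. Martirosyan. Uniqueness of Gibbs states in lattice models with one ground state. \emph{Theoret. and Math. Phys.} 63 (1985).

\bibitem{Ott1} S.~Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377 (2020). arXiv:1905.12928, whose numbering we use.

\bibitem{Ott2} S.~Ott. Weak mixing and analyticity in Random Cluster and low temperature Ising models. arXiv:2003.05879.

\bibitem{PS} S.~A. Pirogov and Ya.~G. Sinai. Phase diagrams of classical lattice systems. \emph{Theoret. and Math. Phys.} 25 (1975) and 26 (1976).

\bibitem{Pisztora} \'A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996).

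\bibitem{RS} G.~Ray and Y.~Spinka. Finitary codings for gradient models and a new graphical representation for the six-vertex model. \emph{Random Structures Algorithms} 61 (2022).

\bibitem{Z84} M.~Zahradn\'ik. An alternate version of Pirogov--Sinai theory. \emph{Comm. Math. Phys.} 93 (1984).

\bibitem{Z87} M.~Zahradn\'ik. Analyticity of low-temperature phase diagrams of lattice spin models. \emph{J. Stat. Phys.} 47 (1987).

\end{thebibliography}

\end{document}
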